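\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Multipliers with bounded Cauchy integral]{On multipliers with bounded Cauchy integral: an explicit solution of a problem of P.~W.~Jones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cauchy integral, Denjoy conjecture, correction theorems, Muckenhoupt weights}
\subjclass[2020]{42B20, 30C85, 42A20, 42B25}

\begin{abstract}
Given a bounded positive function $f$ on a Lipschitz curve, can one write down a multiplier $m$, $0\le m\le 1$, such that $mf$ keeps most of the mass of $f$ and its Cauchy integral $\Ca(mf)$ is bounded? Such multipliers exist by the Hahn--Banach theorem, and it is a problem of P.~W.~Jones to construct one. We show that the equation $m=1-\eps|\Ca(mf)|$, solved by successive approximations, does this. Its solution is a Muckenhoupt weight and has the largest possible mass. In particular, we obtain a constructive proof of the Denjoy conjecture. The method applies to all Calder\'on--Zygmund operators, without a doubling assumption on the measure. It also gives constructive and stronger forms of S.~V.~Kislyakov's sharp correction theorems for singular integrals and for Fourier sums.
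\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\CC$ be the graph of a Lipschitz function, equipped with the arc length $ds$. The Cauchy integral of $g\in L^2(\Gamma)$ is
$$
\Ca g(z)=\int_\Gamma\frac{g(\zeta)}{z-\zeta}\,ds(\zeta),
$$
taken as a principal value when $z\in\Gamma$. By the theorem of Calder\'on and Coifman--McIntosh--Meyer \cite{Cal,CMM}, $\Ca$ is bounded on $L^2(\Gamma)$, with norm controlled by the Lipschitz constant. It is not bounded on $L^\infty(\Gamma)$.

The best known consequence of this theorem is the Denjoy conjecture: if a compact subset $E$ of a rectifiable curve has positive length, then there is a nonconstant bounded analytic function on $\CC\setminus E$. One reduces the matter to the case $E\subset\Gamma$ and finds a nonzero function $m$ on $E$, $0\le m\le1$, with bounded Cauchy integral. This last step is a pure existence argument, in which the weak type $(1,1)$ inequality is dualized by the Hahn--Banach theorem; see \cite{Uy,DO} and the discussion in \cite{Mat}.

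Jones \cite{Jones} asked for a construction of such a multiplier. Motivated by this problem, Jones and M\"uller \cite{JM} solved its analogues for the dyadic square function and, by means of conditioned Brownian motion, for the Littlewood--Paley square function. Tselishchev \cite{Ts} did the same for the square functions of arbitrary discrete filtrations, and recorded that the original question about Cauchy integrals was still open. Our first theorem answers it.

\begin{theorem}\label{cauchy}
There are $\eps_0,C>0$, depending only on the Lipschitz constant of $\Gamma$, with the following property. Let $f\in L^2(\Gamma)$, $|f|\le1$, and $0<\eps\le\eps_0$. Put
\begin{equation}\label{iter}
m_0=1,\qquad m_{k+1}=1-\eps|\Ca(m_kf)|.
\end{equation}
Then $m_k$ converges a.e. to a function $m$, $\|m-m_k\|_2\le C\eps2^{-k}\|f\|_2$, and
\begin{gather}
0<m\le1\quad\text{a.e.},\qquad \|\log m\|_{\BMO(\Gamma)}\le C\eps;\label{c1}\\
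|\Ca(mf)|<1/\eps\quad\text{a.e. on $\Gamma$ and everywhere in $\CC\setminus\Gamma$};\label{c2}\\
\int_\Gamma mf\,ds\ge(1-C\eps)\int_\Gamma f\,ds\quad\text{if $0\le f\in L^1(\Gamma)$.}\label{c3}
\end{gather}
\end{theorem}

The convergence of \eqref{iter} is just the contraction principle. The content of the theorem is that the limit is \emph{positive}, although already $m_1$ is in general unbounded from below. Once this is known, the bound for $\Ca(mf)$ on $\Gamma$ is read off from the identity $m+\eps|\Ca(mf)|=1$. By the John--Nirenberg inequality, \eqref{c1} implies that for any $p>1$ and all sufficiently small $\eps$ the multiplier is a Muckenhoupt weight, with $[m]_{A_p}\le1+C_p\eps$.

If only a bounded analytic function is wanted, a linear formula is enough.

\begin{theorem}\label{denjoy}
Let $E\subset\Gamma$ be a compact set of length $|E|>0$, and let $R$ be the operator $g\mapsto\re\Ca(g1_E)|_E$ on the real space $L^2(E)$. For $0<\eps\le\eps_0$ put
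$$
w=\sum_{k\ge0}(-\eps R)^k1,\qquad F(z)=\eps\int_E\frac{w(\zeta)}{z-\zeta}\,ds(\zeta).
$$
Then $w>0$ a.e. on $E$. The function $\Phi=F/(2-F)$ is analytic in $\CC\setminus E$, satisfies $|\Phi|<1$ there, and $\lim_{z\to\infty}z\Phi(z)\ge\eps|E|/4$.
\end{theorem}

The proofs make no use of analyticity, so we pass to a general setting. Let $0<n\le d$ and let $\mu$ be a nonzero Borel measure on $\R^d$ such that
\begin{equation}\label{growth}
\mu(B(x,r))\le r^n\quad\text{for all open balls }B(x,r).
\end{equation}
We call $\mu$ \emph{regular} if also $\mu(B(x,r))\ge c_0r^n$ for $x\in\supp\mu$ and $r\le\diam\supp\mu$. In this case $\BMO(\mu)$ and $A_p$ are defined by balls centered on $\supp\mu$.

A \emph{singular integral} is a linear operator $T:L^2(\mu)\to L^2(\mu;\CC^l)$ of norm at most $A_0$ such that $Tg(x)=\int K(x,y)g(y)\,d\mu(y)$ for $\mu$-a.e. $x\notin\supp g$, where
\begin{equation}\label{kernel}
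|K(x,y)|\le\frac{A_0}{|x-y|^n},\qquad |K(x,y)-K(x',y)|\le\frac{A_0|x-x'|^\alpha}{|x-y|^{n+\alpha}}
\end{equation}
whenever $x\ne y$ and $|x-x'|\le|x-y|/2$. Here $0<\alpha\le1$. The truncated integrals $T_\rho g(x)=\int_{|x-y|\ge\rho}K(x,y)g(y)\,d\mu(y)$ are defined for every $x\in\R^d$.

We also consider two operators on the unit circle $\TT\subset\R^2$, with $\mu$ the normalized length. Let $u$ be the harmonic extension of $g$ to the disc $\DD$, and let $P_Ig(x)=\sum_{k\in I}\hat g(k)x^k$. We put
$$
Gg(x)=\Big(\int_\DD|\nabla u(z)|^2\frac{(1-|z|)^2}{|z-x|^2}\,d^2z\Big)^{1/2},\quad
V_qg(x)=\sup_{\mathcal I}\Big(\sum_{I\in\mathcal I}|P_Ig(x)|^q\Big)^{1/q},
$$
where $\mathcal I$ runs over finite families of disjoint finite intervals of integers. Thus $G$ is the Poisson-weighted Littlewood--Paley square function, which dominates the Lusin area integral, and $V_q$ measures the $q$-variation of the Fourier sums.

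\begin{theorem}\label{correction}
Let $T$ be a singular integral, or $T=G$, or $T=V_q$ with $q>2$. There are $\eps_0,C>0$ such that for $f\in L^2(\mu)$ with $|f|\le1$, for $0<\eta\le1$ and for $0<\eps\le\eps_0$, the iteration \eqref{coriter} below converges geometrically to a function $m$ with
\begin{gather}
0<m\le1\quad\text{a.e.},\qquad\mu\{m\ne1\}\le\eta\|f\|_2^2;\label{k1}\\
\|T(mf)\|_\infty\le C(\eps^{-1}+\log\eta^{-1});\label{k2}\\
\|\log m\|_{\BMO(\mu)}\le C\eps\quad\text{if $\mu$ is regular.}\label{k3}
\end{gather}
The map $f\mapsto mf$ is $2$-Lipschitz in $L^2(\mu)$. For a singular integral, the bound in \eqref{k2} also holds for $|T_\rho(mf)(x)|$ with any $x\in\R^d$ and $\rho>0$. The constants depend only on $d,\alpha,A_0$, or on $q$, and for \eqref{k3} also on $c_0$.
\end{theorem}

For singular integrals and for the supremum of the Fourier sums, the logarithmic bound goes back to Kislyakov \cite{Kis79,Kis}, whose proofs rest on duality. This order is sharp. The classical construction of Men'shov gives only $C/\eta$; see \cite{St,KP} for the history and for later results. Problem~2 of \cite{Ts} raises the question of $A_\infty$ multipliers in these theorems. Estimate \eqref{k3} provides them, although by a direct method and not by the abstract one proposed there.

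Let us point out three special cases. Let $T$ be the Beurling transform and $f=1_E$, where $E$ is compact and has positive area. The planar Cauchy transform of $m1_E$ then has both first derivatives bounded. So it is an explicit nonconstant Lipschitz function analytic off $E$; the existence of such a function is Uy's theorem \cite{Uy}. For $T=G$ we obtain a multiplier of Jones--M\"uller type without Brownian motion, as was hoped in \cite{Ts}. For $T=V_q$ the bound \eqref{k2} holds at every point, by lower semicontinuity. Hence the Fourier sums of $mf$ are uniformly bounded and converge everywhere, with uniformly bounded $q$-variation.

One might expect an explicit multiplier to be less efficient than the best one supplied by the Hahn--Banach theorem. In fact it is extremal for each individual $f$.

\begin{theorem}\label{extremal}
Let $T$ be a singular integral such that $K(y,x)$ also satisfies \eqref{kernel}. Let $f\in L^1(\mu)$, $0\le f\le1$, $\lambda\ge0$ and $0<\eps\le\eps_0(d,\alpha,A_0)$. Let $m\in1+L^2(\mu)$ be the solution of $m+\eps(|T(mf)|-\lambda)_+=1$. If $b$ is a bounded real function with
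\begin{equation}\label{competitor}
b+\eps(|T(bf)|-\lambda)_+\le1\quad\text{a.e.},
\end{equation}
then $\int bf\,d\mu\le\int mf\,d\mu$, with equality only if $bf=mf$ a.e.
\end{theorem}

Here $0<m\le1$ and $|T(mf)|<\lambda+1/\eps$, while no multiplier $0\le b\le1$ with $|T(bf)|\le\lambda$ retains more mass than $m$.

All four theorems follow from one positivity principle, Theorem~\ref{general}. Its nearest classical relative is the solution of the Beltrami equation by a Neumann series, where the Jacobian is positive and has logarithm in $\BMO$ \cite{Rei}. Resolvents of the Cauchy operator also occur in Murai's work on analytic capacity \cite{Mur}, which is based on Garabedian's duality. Both rely on function theory in the plane, whereas our argument is an induction on scales.

The positivity principle is proved in Section~2. Sections~3--5 derive the theorems from it, and Section~6 lists two questions.

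\section{The positivity principle: explicit construction}

\subsection{Formulation of the general theorem}

Let $\mu$ satisfy \eqref{growth}. Fix $0<\delta\le1$ and a set $X$ with $\supp\mu\subset X\subset\R^d$. In this section all balls are centered in $X$. For a ball $B$ of radius $r$ we write
$$
\langle g\rangle_B=\Big(\frac1{r^n}\int_B|g|^2\,d\mu\Big)^{1/2},\qquad \tau_B(g)=\sup_{k\ge1}2^{-k\delta}\langle g\rangle_{2^kB}.
$$
Let $N$ be a map, not necessarily linear, from $L^2(\mu)$ to $L^2(\mu;\R)$. We call it \emph{admissible} if the following conditions hold with some $A>0$.

\begin{itemize}
\item[A1.] $N0=0$ and $\|Ng-Ng'\|_2\le A\|g-g'\|_2$ for all $g,g'$.
\item[A2.] For every $g\in L^2(\mu)$ one can assign real numbers $N_Bg$ to the balls $B$ so that $N_{2^kB}\,g\to0$ as $k\to\infty$ and
\begin{gather}
|N(g1_{\R^d\setminus2B})-N_Bg|\le A\tau_B(g)\quad\text{a.e. on }B;\label{far}\\
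|N_Bg-N_{2B}g|\le A\tau_B(g).\label{step}
\end{gather}
\end{itemize}

If $N$ is admissible and $\psi:\R\to\R$ is $1$-Lipschitz with $\psi(0)=0$, then $\psi\circ N$ is admissible with the same constants and the numbers $\psi(N_Bg)$.

\begin{theorem}\label{general}
Let $N$ be admissible, $f\in L^2(\mu)$, $|f|\le1$, and $0<\eps\le\eps_1:=2^{-d-4}\delta/A$. Then the equation
\begin{equation}\label{eq}
m=1-\eps N(mf)
\end{equation}
has exactly one solution in $1+L^2(\mu)$. The iterates $m_0=1$, $m_{k+1}=1-\eps N(m_kf)$ converge to it a.e., and
\begin{equation}\label{rate}
\|m-m_k\|_2\le2(\eps A)^{k+1}\|f\|_2.
\end{equation}
Moreover, $m>0$ a.e., and $N_B(mf)<1/\eps$ for every ball $B$. If $\mu$ is regular and $\eps A\le c(d,c_0)$, then $\|\log m\|_{\BMO(\mu)}\le C(d,c_0)\,\eps A$.
\end{theorem}

\subsection{Outline of proof}

By A1, the right-hand side of \eqref{eq} is a contraction of the affine space $1+L^2(\mu)$ with constant $\eps A\le1/32$. Also $\|m_1-m_0\|_2\le\eps A\|f\|_2$. This gives existence, uniqueness and \eqref{rate}. Since $\sum_k\|m_{k+1}-m_k\|_2<\infty$, the iterates converge a.e.

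To prove positivity we compare $m$ on a ball $B$ with the number
$$
h_B=1-\eps N_B(mf),
$$
which is the value suggested by the distant part of $mf$. As $\mu$ need not be doubling, we measure balls by
$$
v(B)=\sup_{k\ge0}2^{-k(d+1)}\mu(2^kB)>0.
$$
For a ball of radius $r$ we have
\begin{equation}\label{v}
\mu(B)\le v(B)\le r^n,\qquad v(2B)\le2^{d+1}v(B).
\end{equation}
Put $\kappa=2^{d+2}\eps A$, so that $\kappa\le\delta/4$. The main point is that the error of the comparison is small \emph{relative to $h_B$}, however small $h_B$ may be.

\begin{lemma}\label{main}
For every ball $B$ we have $h_B>0$ and
$$
\int_B|m-h_B|^2\,d\mu\le(2\kappa h_B)^2\,v(B).
$$
\end{lemma}

We prove this in Subsection~2.3. The inequality $h_B>0$ means that $N_B(mf)<1/\eps$. Next, $|m-h_B|\ge h_B$ on the set $Z=\{m\le0\}$, and therefore
\begin{equation}\label{Z}
\mu(Z\cap B)\le v(B)/4.
\end{equation}

By the differentiation theorem for Radon measures, $\liminf_{r\to0}r^{-d}\mu(B(x,r))>0$ for $\mu$-a.e. $x$. For such $x$ the numbers $2^{j(d+1)}\mu(B(x,2^{-j}))$ tend to infinity as $j\to+\infty$. By \eqref{growth} they are bounded for $j\le0$. Hence for infinitely many $j>0$ the $j$-th number is at least as large as all preceding ones. This says that $v(B)=\mu(B)$ for $B=B(x,2^{-j})$. By \eqref{Z}, such a point $x$ is not a $\mu$-density point of $Z$. Consequently $\mu(Z)=0$.

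Finally, let $\mu$ be regular. For balls centered on $\supp\mu$ we have $v(B)\le\mu(B)/c_0$. This follows from \eqref{v} if $r\le\diam\supp\mu$, and otherwise $v(B)=\mu(B)$. So Lemma~\ref{main} gives, for these balls,
\begin{equation}\label{GR}
\frac1{\mu(B)}\int_B|m-h_B|\,d\mu\le\theta h_B,\qquad\theta=2\kappa c_0^{-1/2}.
\end{equation}
This is a condition of Gurov--Reshetnyak type \cite{GR}, and the last assertion of the theorem follows from the next lemma.

\begin{lemma}\label{log}
Let $\mu$ be regular and $m>0$ a.e. Suppose that \eqref{GR} holds, with some $h_B>0$, for all balls centered on $\supp\mu$. If $\theta\le c(d,c_0)$, then $\|\log m\|_{\BMO(\mu)}\le C(d,c_0)\theta$.
\end{lemma}

\subsection{Proof of Lemma~\ref{main}}

For $j\ge0$ put $B_j=2^jB$, $v_j=v(B_j)$, $h_j=h_{B_j}$ and
$$
a_j=\Big(\frac1{v_j}\int_{B_j}m^2\,d\mu\Big)^{1/2},\qquad b_j=\sup_{k\ge1}2^{-k\delta}a_{j+k}=2^{-\delta}\max(a_{j+1},b_{j+1}).
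$$
By \eqref{rate} with $k=0$ we have $a_j\le1+2\eps A\|f\|_2v_j^{-1/2}$. Also $v_j\ge\mu(B_j)\to\mu(\R^d)\ge\|f\|_2^2$. Thus $\limsup_j a_j<3/2$, and in particular all $b_j$ are finite.

Since $|f|\le1$, \eqref{v} gives $\tau_{B_j}(mf)\le b_j$. We write
$$
h_j-m=\eps\big[N(mf)-N(mf1_{\R^d\setminus B_{j+1}})\big]+\eps\big[N(mf1_{\R^d\setminus B_{j+1}})-N_{B_j}(mf)\big],
$$
and estimate the first bracket by A1 and the second by \eqref{far}. Using \eqref{v} and $a_{j+1}\le2b_j$, we get
\begin{equation}\label{osc}
\Big(\frac1{v_j}\int_{B_j}|m-h_j|^2\,d\mu\Big)^{1/2}\le\eps A\big(2^{(d+1)/2}a_{j+1}+b_j\big)\le\kappa b_j.
\end{equation}
From \eqref{osc} and \eqref{step} it follows that
\begin{equation}\label{rec}
a_j\le|h_j|+\kappa b_j,\qquad|h_j-h_{j+1}|\le\kappa b_j.
\end{equation}

We now show by downward induction that
\begin{equation}\label{claim}
h_j>0\quad\text{and}\quad b_j\le2h_j\qquad\text{for all }j\ge0.
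\end{equation}
For large $j$ this is true because $h_j\to1$ and $b_j\le3/2$. Suppose that \eqref{claim} holds for $j+1$. By \eqref{rec}, $a_{j+1}\le(1+2\kappa)h_{j+1}\le2h_{j+1}$, and so
$$
b_j=2^{-\delta}\max(a_{j+1},b_{j+1})\le2\cdot2^{-\delta}h_{j+1}.
$$
By \eqref{rec} again,
$$
h_j\ge h_{j+1}-\kappa b_j\ge(1-2\kappa)h_{j+1}\ge(1-\delta/2)h_{j+1}\ge2^{-\delta}h_{j+1},
$$
where the last step uses the convexity of $2^{-\delta}$ on $[0,1]$. These two estimates give \eqref{claim} for $j$. The lemma follows from \eqref{claim} and \eqref{osc} with $j=0$. \qed

\subsection{Proof of Lemma~\ref{log}}

This is the argument of John and Str\"omberg (see \cite{Str}), which we include for completeness. All balls are now centered on $\supp\mu$. Choose $C_1\ge1$ such that $\mu(10B)\le C_1\mu(B)$ for all $B$. Put $t=2C_1^2\theta$ and assume that $t\le1/2$. Let $\pi_L(s)=\max(-L,\min(s,L))$ and
$$
\Omega=\sup_B\frac1{\mu(B)}\int_B|\pi_L(\log m)-\pi_L(\log h_B)|\,d\mu\le2L.
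$$

Fix a ball $B$ of radius $r$, and put $h=h_{9B}$ and $\varphi=|m/h-1|$. If $y\in B\cap\supp\mu$ and $r\le\rho\le8r$, then the mean of $\varphi$ over $B(y,\rho)$ is at most $C_1\theta\le t$. Let $Y$ be the set of Lebesgue points $y\in B\cap\supp\mu$ of $\varphi$ with $\varphi(y)>t$. For $y\in Y$ take the largest $\rho=2^{-j}r$, $j\ge1$, for which the mean of $\varphi$ over $B(y,\rho)$ exceeds $t$. The mean over $B(y,8\rho)$ is then at most $t$. By Vitali's lemma we can select disjoint balls $B_i$ of this kind with $Y\subset\bigcup8B_i$. We have
$$
\sum_i\mu(8B_i)\le\frac{C_1}t\int_{9B}\varphi\,d\mu\le\frac{C_1^2\theta}t\mu(B)=\frac{\mu(B)}2.
$$

If $B'$ is $B$ or one of the balls $8B_i$, then $|h_{B'}-h|\le\theta h_{B'}+th$, whence $|\log h_{B'}-\log h|\le3t$. Also $|\log m-\log h|\le2t$ a.e. on $B\setminus Y$. Therefore
$$
\int_B|\pi_L(\log m)-\pi_L(\log h_B)|\,d\mu\le5t\mu(B)+(\Omega+6t)\sum_i\mu(8B_i)\le\Big(8t+\frac\Omega2\Big)\mu(B).
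$$
Hence $\Omega\le16t$, and we let $L\to\infty$. This proves the lemma and Theorem~\ref{general}. \qed

\section{Proof of Theorems \ref{cauchy} and \ref{denjoy}: singular integrals}

\subsection{Verification of conditions A1 and A2}

\begin{lemma}\label{sio}
Let $T$ be a singular integral and let $\psi:\CC^l\to\R$ be $1$-Lipschitz with $\psi(0)=0$. Then $Ng=\psi(Tg)$ is admissible, with $X=\R^d$, $\delta=\alpha/2$, $A=C(d,\alpha)A_0$ and $N_{B(x,r)}g=\psi(T_{2r}g(x))$.
\end{lemma}

\begin{proof}
Condition A1 is clear. Let $B=B(x,r)$. By \eqref{growth} and the Cauchy--Schwarz inequality, $\int_{2^kB}|g|\,d\mu\le(2^kr)^n\langle g\rangle_{2^kB}$. We split $\R^d\setminus2B$ into the annuli $2^{k+1}B\setminus2^kB$ and use \eqref{kernel}. For a.e. $x'\in B$ this gives
$$
|T(g1_{\R^d\setminus2B})(x')-T_{2r}g(x)|\le2^nA_0\sum_{k\ge1}2^{-k\alpha}\langle g\rangle_{2^{k+1}B}\le C(d,\alpha)A_0\tau_B(g).
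$$
In the same way $|T_{2r}g(x)-T_{4r}g(x)|\le2^nA_0\langle g\rangle_{4B}\le2^{d+1}A_0\tau_B(g)$. Finally, \eqref{growth} implies that $\int_{|x-y|\ge\rho}|x-y|^{-2n}\,d\mu(y)=O(\rho^{-n})$, so $T_\rho g(x)\to0$ as $\rho\to\infty$.
\end{proof}

\subsection{The Cauchy integral}

Let $M$ be the Lipschitz constant of $\Gamma$ and $L=2\sqrt{1+M^2}$. The measure $d\mu=ds/L$ satisfies \eqref{growth} with $d=2$, $n=1$, and is regular. By \cite{CMM}, $\Ca$ is a singular integral with respect to $\mu$, with kernel $L/(z-\zeta)$.

For Theorem~\ref{cauchy} we apply Theorem~\ref{general} and Lemma~\ref{sio} with $\psi(z)=|z|$. This gives the convergence of \eqref{iter}, the properties \eqref{c1}, and the bound \eqref{c2} on $\Gamma$. If $z\notin\Gamma$, then $|\Ca(mf)(z)|=N_B(mf)<1/\eps$ for a small ball $B$ centered at $z$. If $0\le f\le1$, then
$$
\int(1-m)f\,ds\le\|1-m\|_2\|f\|_2\le C\eps\|f\|_2^2\le C\eps\int f\,ds,
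$$
which is \eqref{c3}.

For Theorem~\ref{denjoy} we take $\psi(z)=\re z$ and $f=1_E$. On $E$ the iterates $m_k$ are the partial sums of the series for $w$, so $w=m|_E>0$. For $z\notin E$ and a small ball $B$ centered at $z$ we have $\re F(z)=\eps N_B(mf)<1$, that is, $|F(z)|<|2-F(z)|$. By \eqref{rate}, $\int_Ew\,ds\ge(1-2\eps A)|E|\ge|E|/2$. It remains to note that $z\Phi(z)\to\frac\eps2\int_Ew\,ds$ as $z\to\infty$. \qed

\section{Proof of Theorem \ref{correction}: correction on a set of small measure}

\subsection{Outline of proof}

In each of the three cases we use an admissible operator $S\ge0$ such that $S(g+g')\le Sg+Sg'$ and $|Tg|\le2Sg$. For a singular integral we take $Sg=|Tg|$, which is admissible by Lemma~\ref{sio}. For the square function we take $S=G$, and for $V_q$ we take the operator $W$ defined in \eqref{W}. The admissibility of $G$ and $W$ is checked in Subsection~4.2. Let $A$ and $\eps_1$ be the constants of Theorem~\ref{general} for $S$.

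We need an exponential distribution estimate. It follows from Theorem~\ref{general} by the repeated correction that is customary in this subject.

\begin{lemma}\label{tail}
If $g\in L^2(\mu)$, $|g|\le1$, and $k\ge0$ is an integer, then
$$
\mu\{Sg>A+k/\eps_1\}\le4^{-k}\|g\|_2^2.
$$
\end{lemma}

\begin{proof}
Put $g_0=g$. Given $g_j$ with $|g_j|\le1$, let $w_j$ solve $w_j=1-\eps_1S(w_jg_j)$, and put $g_{j+1}=(1-w_j)g_j$. By Theorem~\ref{general}, $0<w_j\le1$. Hence $S(w_jg_j)<1/\eps_1$, $|g_{j+1}|\le1$, and
$$
\|g_{j+1}\|_2\le\|1-w_j\|_2\le\eps_1A\|g_j\|_2\le\|g_j\|_2/2.
$$
Since $g=\sum_{j<k}w_jg_j+g_k$, we have $Sg\le k/\eps_1+Sg_k$. By A1 and Chebyshev's inequality, $\mu\{Sg_k>A\}\le\|g_k\|_2^2\le4^{-k}\|g\|_2^2$.
\end{proof}

Put $\lambda=A+\lceil\log_4\eta^{-1}\rceil/\eps_1$. The multiplier of Theorem~\ref{correction} is the limit of
\begin{equation}\label{coriter}
m_0=1,\qquad m_{k+1}=1-\eps\big(S(m_kf)-\lambda\big)_+.
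\end{equation}
Theorem~\ref{general}, applied to $Ng=(Sg-\lambda)_+$, gives $0<m\le1$ and \eqref{k3}. Positivity of $m$ means that $S(mf)<\lambda+1/\eps$, which implies \eqref{k2}. For a singular integral, the inequality $N_B(mf)<1/\eps$ gives the same bound for all truncations. Next, $\{m\ne1\}=\{S(mf)>\lambda\}$, so \eqref{k1} follows from Lemma~\ref{tail} with $g=mf$. Finally, if $m'$ corresponds to $f'$, then
$$
\|mf-m'f'\|_2\le\|f-f'\|_2+\|m-m'\|_2\le\|f-f'\|_2+\eps A\|mf-m'f'\|_2.
$$
This gives the Lipschitz property.

\subsection{Verification of conditions on the circle}

Here $X=\TT$, $d=2$, $n=1$ and $\delta=1/2$. Both operators will have the form $Sg(x)=\|\Lambda_xg\|$, where $\Lambda_x$ is linear and the norm is allowed to be infinite. So A1 follows from boundedness on $L^2$. We claim that A2 then follows from the estimate
\begin{equation}\label{smooth}
\|\Lambda_yg-\Lambda_xg\|\le Cr\rho^{-3/2}\sqrt{\log(\rho/r)}\,\|g\|_2,
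\end{equation}
required whenever $x,y\in\TT$, $|y-x|<r\le\rho/2$ and $g=0$ on $B(x,\rho)$.

Indeed, let $B=B(x,r)$ and $g'=g1_{\TT\setminus2B}$. We apply \eqref{smooth} with $\rho=2^kr$ to the part of $g$ in $2^{k+1}B\setminus2^kB$ and add up. For $y\in B\cap\TT$ we obtain
$$
\|\Lambda_yg'-\Lambda_xg'\|\le C\sum_{k\ge1}\sqrt k\,2^{-k}\langle g\rangle_{2^{k+1}B}\le C\tau_B(g).
$$
As $Sg'$ is finite a.e., the number $S_Bg:=Sg'(x)$ is finite and satisfies \eqref{far}. If $r>1$, then $S_Bg=S_{2B}g=0$. If $r\le1$, put $g''=g1_{\TT\setminus4B}$. On $B$ the functions $Sg'$ and $Sg''$ differ from $S_Bg$ and $S_{2B}g$ by at most $C\tau_B(g)$, because $\tau_{2B}(g)\le2\tau_B(g)$. Also
$$
\|Sg'-Sg''\|_2\le C\|g1_{4B}\|_2\le C\mu(B)^{1/2}\tau_B(g).
$$
Taking quadratic means over $B$ gives \eqref{step}, and the claim is proved.

\subsubsection{The square function}

Let $\Lambda_xg$ be the function $(1-|z|)\nabla u(z)/|z-x|$, with the norm of $L^2(\DD)$. Since $\int_\TT|z-x|^{-2}\,d\mu(x)=(1-|z|^2)^{-1}$, the Littlewood--Paley identity gives
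\begin{equation}\label{LP}
\|Gg\|_2^2\le\int_\DD(1-|z|)|\nabla u|^2\,d^2z\le C\|g\|_2^2.
\end{equation}

The left-hand side of \eqref{smooth} is the $L^2(\DD)$ norm of $\omega|\nabla u|$, where
$$
\omega(z)=(1-|z|)\big||z-y|^{-1}-|z-x|^{-1}\big|\le1.
$$
If $|z-x|\ge3r/2$, then $\omega(z)\le3r(1-|z|)|z-x|^{-2}$. Recall also that $1-|z|\le|z-x|$. In the region $|z-x|\ge3\rho/4$ we thus have $\omega^2\le Cr^2\rho^{-3}(1-|z|)$, and \eqref{LP} gives the required bound. In the region $|z-x|<3\rho/4$ we have
$$
|\nabla u(z)|\le C\int_{|\zeta-x|\ge\rho}\frac{|g(\zeta)|}{|\zeta-x|^2}\,d\mu(\zeta)\le C\rho^{-3/2}\|g\|_2.
$$
The integral of $\omega^2\le\min(1,9r^2|z-x|^{-2})$ over this region is at most $Cr^2\log(\rho/r)$. This proves \eqref{smooth}.

\subsubsection{The variation of Fourier sums}

We use the variational Carleson theorem \cite{OSTTW}: for $q>2$, the $q$-variation of the sequence of symmetric Fourier sums of $g$ has $L^2(\TT)$ norm at most $C_q\|g\|_2$. Applying it to the parts of $g$ with positive and with negative spectrum, we get $\|V_qg\|_2\le C_q\|g\|_2$.

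To obtain smoothness in $x$ we split each $P_I$ in two and remove the oscillating factors, in the spirit of \cite{RdF}. For $I=\{a,\dots,b-1\}$ and $\ell=b-a$ put
$$
Q_I^-g(x)=\sum_{k\in I}\frac{b-k}\ell\hat g(k)x^{k-a},\qquad Q_I^+g(x)=\sum_{k\in I}\frac{k-a}\ell\hat g(k)x^{k-b}.
$$
Let $\Lambda_xg$ be the family of all numbers $Q_I^\pm g(x)$, with the norm
\begin{equation}\label{W}
Wg(x)=\sup_{\mathcal I}\Big(\sum_{I\in\mathcal I}\big(|Q_I^-g(x)|^q+|Q_I^+g(x)|^q\big)\Big)^{1/q}.
\end{equation}
Since $P_Ig=x^aQ_I^-g+x^bQ_I^+g$, we have $V_qg\le2Wg$. On the other hand,
$$
x^aQ_I^-g=\int_0^1P_{I\cap[a,a+s\ell)}g\,ds,\qquad x^bQ_I^+g=\int_0^1P_{I\cap[a+s\ell,b)}g\,ds.
$$
So $Wg\le2V_qg$ by Minkowski's inequality, and $W$ is bounded on $L^2$.

The derivatives of $Q_I^-g$ and $Q_I^+g$ along the circle both have modulus $|D_I|$, where
$$
D_I(\xi)=\sum_kc_I(k)\hat g(k)\xi^k,\qquad c_I(k)=\frac{(k-a)(b-k)}\ell1_I(k).
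$$
It suffices to prove that, for every family $\mathcal I$ and every $\xi\in\TT$,
\begin{equation}\label{D}
\sum_{I\in\mathcal I}|D_I(\xi)|^2\le C\rho^{-3}\|g\|_2^2\quad\text{if $g=0$ on }B(\xi,\rho).
\end{equation}
Indeed, in the situation of \eqref{smooth} we may use \eqref{D}, with $\rho/2$ in place of $\rho$, at each point of the shorter arc from $x$ to $y$. We integrate along this arc and bound the $\ell^q$ norm by the $\ell^2$ norm. This gives \eqref{smooth}.

By rotation we may assume that $\xi=1$. If $\ell\le1/\rho$, then $|D_I(1)|^2\le\rho^{-3}\sum_{k\in I}|\hat g(k)|^2$ by the Cauchy--Schwarz inequality. So the short intervals satisfy \eqref{D}.

For the other intervals put $g_j(\zeta)=g(\zeta)(1-\zeta)^{-j}$, $j=0,1,2$. Then $\|g_j\|_2\le\rho^{-j}\|g\|_2$ and $\hat g_{j-1}(k)=\hat g_j(k)-\hat g_j(k-1)$. Summing by parts twice, we get
$$
D_I(1)=\sum_k\big(c_I(k)-2c_I(k+1)+c_I(k+2)\big)\hat g_2(k).
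$$
The second differences here vanish outside $J=I\cup\{a-1\}$. They equal $(\ell-1)/\ell$ at the two ends of $J$ and $-2/\ell$ in between. Hence
$$
\frac{|D_I(1)|^2}{16}\le\max_{k\in J}|\hat g_2(k)|^2\le\frac1\ell\sum_{k\in J}|\hat g_2(k)|^2+\sum_{k\in I}|\hat g_1(k)|\big(|\hat g_2(k)|+|\hat g_2(k-1)|\big).
$$
Each integer lies in at most two of the sets $J$. So the sum of the right-hand sides over the intervals with $\ell>1/\rho$ is at most
$$
2\rho\|g_2\|_2^2+2\|g_1\|_2\|g_2\|_2\le4\rho^{-3}\|g\|_2^2.
$$
This proves \eqref{D} and completes the proof of Theorem~\ref{correction}. \qed

\section{Proof of Theorem \ref{extremal}: the linearized equation}

Put $\psi(z)=(|z|-\lambda)_+$. By Theorem~\ref{general} and Lemma~\ref{sio}, the solution $m$ exists, is unique, and satisfies $0<m\le1$. We now apply the positivity principle a second time, to the transposed linearization of the equation.

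Let $s=T(mf)/|T(mf)|$ where $|T(mf)|>\lambda$, and $s=0$ elsewhere. With a dot denoting the bilinear product in $\CC^l$, we have pointwise
\begin{equation}\label{convex}
\psi(z)-\psi(T(mf))\ge\re\big(\bar s\cdot(z-T(mf))\big),\qquad z\in\CC^l.
\end{equation}
Let $T^t$ be the transpose of $T$. The operator $g\mapsto T^t(\bar sg)$ is a scalar singular integral with kernel $K(y,x)\cdot\bar s(y)$ and the same constants $A_0,\alpha$. By Theorem~\ref{general} and Lemma~\ref{sio}, there is $w\in1+L^2(\mu)$ such that
$$
w=1-\eps\re T^t(\bar swf),\qquad w>0\quad\text{a.e.}
$$

Let $b$ satisfy \eqref{competitor}. Put $e=1-b-\eps\psi(T(bf))\ge0$ and $g=(b-m)f$. By \eqref{convex},
$$
b-m\le-e-\eps\re(\bar s\cdot Tg).
$$
We multiply this by $wf\ge0$ and integrate. All integrals converge, since $g$ and $wf$ belong to $L^1\cap L^2$. We obtain
$$
\int gw\,d\mu\le-\int ewf\,d\mu-\eps\int g\re T^t(\bar swf)\,d\mu=-\int ewf\,d\mu+\int g(w-1)\,d\mu.
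$$
Thus $\int(b-m)f\,d\mu\le-\int ewf\,d\mu\le0$.

In the case of equality $ef=0$ a.e. Then $m'=1-\eps\psi(T(bf))$ satisfies $m'f=bf$, so it solves the same equation as $m$. By uniqueness $m'=m$, and hence $bf=mf$. \qed

\section{Open problems}

\textbf{Problem 1.} The induction in Lemma~\ref{main} uses the power decay in the definition of $\tau_B$. Does the equation $m=1-\eps|T(mf)|$ have a positive solution for small $\eps$ when $T$ is a rough homogeneous singular integral whose kernel is merely bounded on the sphere?

\textbf{Problem 2.} By Tolsa's theorem \cite{Tol}, every compact set of positive analytic capacity carries a nonzero measure of linear growth for which the Cauchy operator is bounded on $L^2$. Given such a measure, Theorem~\ref{general} produces a nonconstant bounded analytic function explicitly. Can the measure itself be obtained by a comparably explicit procedure?

\end{document}
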